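\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{mathtools,amssymb,fullpage,enumitem}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\setenumerate{label=(\arabic*),nosep}
\setitemize{nosep}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\bbU}{\mathbb{U}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
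\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Nil}{Nil}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{The Feigin--Frenkel center of higher Kac--Moody factorization algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue of the Feigin--Frenkel theorem for the higher Kac--Moody factorization algebra of a simple Lie algebra $\g$ on $\C^d$, where $d\ge3$ is odd.
Modulo nilpotent elements, the derived center is nontrivial at exactly one level.
At this critical level it is the polynomial algebra on all derivatives of the basic invariants of $\g$.
The last statement is proved for all classical $\g$ in every odd dimension, and for the exceptional $\g$ apart from ten pairs $(\g,d)$ with $d\le 9$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The \emph{Feigin--Frenkel theorem} \cite{FF92,Fre07} describes the center of the affine vertex algebra $V^\kappa(\g)$ of a simple Lie algebra $\g$.
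Let $P_1,\dots,P_r$ be homogeneous generators of $\C[\g]^\g$.
The center is trivial unless $\kappa$ is critical.
At the critical level it is freely generated by the derivatives of \emph{Segal--Sugawara vectors} whose symbols are the $P_i$.
This is the local input for the quantization of the Hitchin system \cite{BD}.
The original proof uses the Wakimoto realization; see \cite{Ras12,Mol13} for other approaches.
Frenkel and Teleman \cite{FT06} computed the \emph{derived center} $H^*(\g[[z]],\g;V^\kappa(\g))$.
Its quotient by the nilradical is the ordinary center.

Kac--Moody algebras in $d$ complex dimensions were introduced by Faonte, Hennion and Kapranov \cite{FHK19} as dg Lie algebras, and by Gwilliam and Williams \cite{GW21} as factorization algebras.
Their level is an invariant polynomial $\theta$ of degree $d+1$.
Free field realizations were studied in \cite{GW21,GWW25}.
Recently Yano \cite{Yan26} gave a factorization algebra version of the Feigin--Frenkel center for $d=1$.
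For $d>1$ he extracted a critical $(d+1)$-form from the anomaly of a Wakimoto-type map, and wrote down a higher Sugawara vector in the cohomology of the factorization algebra.
The purpose of this note is to prove a Feigin--Frenkel theorem in this setting.

For $d>1$ the question has to be asked on the chain level.
The cohomology of the vacuum module does not depend on $\theta$, and every invariant polynomial defines a class in it which is annihilated by $\g[z_1,\dots,z_d]$.
The level appears only when we ask that the class be annihilated up to coherent homotopy.
For an invariant of degree $m$ this leads to obstructions at each loop order $k=1,\dots,m$, which lie in the cohomology of $\g[z_1,\dots,z_d]$ in degree $k(d-1)+1$.
For $d=1$ the relevant cohomology is known \cite{FGT08}.
In several variables it is not known in general, and for a closely related current superalgebra it contains classes which vanish on the Cartan subalgebra \cite{Cha26}.
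Our proof avoids computing it.

\subsection*{Main results}

Let $d\ge3$ be odd, and let $\bbU_\theta$ be the vacuum module of level $\theta$.
We study the derived center
\[
  \cZ_\theta=H^*(\g[z_1,\dots,z_d],\g;\bbU_\theta)
\]
(see Definition \ref{dfn:center} and \S\ref{ss:minimal}).
It is a graded commutative algebra with commuting derivations $\partial_1,\dots,\partial_d$.
Taking symbols gives a homomorphism
\[
  \chi\colon\cZ_\theta\longrightarrow
  \C[\partial^\nu P_i\mid 1\le i\le r,\ \nu\in\mathbb{Z}_{\ge0}^d]
\]
whose kernel is the nilradical.
The target is the algebra of functions on the space of maps from the formal $d$-dimensional disk to $\h/W$.
The \emph{critical level} is
\[
  \theta_c(x)=-\tfrac12\tr_\g(\ad x)^{d+1}.
\]
Its restriction to $\h$ is the form $-\sum_{\alpha\in\Delta_+}\alpha^{d+1}$ of \cite{Yan26}.

\begin{mainthm}[Theorems \ref{thm:general} and \ref{thm:sugawara}, Proposition \ref{prop:low}]
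\label{main:A}
Let $\g$ be any simple Lie algebra and let $d\ge3$ be odd.
If $\theta\ne\theta_c$, then $\cZ_\theta/\Nil=\C$.
If $\theta=\theta_c$, then the image of $\chi$ contains every invariant polynomial of degree at most $d+1$, in particular the quadratic Casimir.
\end{mainthm}

Define $d_0(\g)$ by the following table.
\[
\begin{array}{c||c|c|c|c}
\hline
\g & A_n,\ B_n,\ C_n,\ D_n & G_2,\ E_6 & F_4,\ E_7 & E_8\\ \hline
d_0(\g) & 3 & 5 & 7 & 11\\ \hline
\end{array}
\]

\begin{mainthm}[Theorems \ref{thm:generators} and \ref{thm:pfaffian}]
\label{main:B}
Let $d\ge d_0(\g)$ be odd.
There exist $S_1,\dots,S_r\in\cZ_{\theta_c}$ with $\chi(S_i)=P_i$.
Their derivatives are algebraically independent, and
\[
  \cZ_{\theta_c}=\C[\partial^\nu S_i\mid 1\le i\le r,\ \nu\in\mathbb{Z}_{\ge0}^d]\oplus\Nil(\cZ_{\theta_c}).
\]
\end{mainthm}

The second sentence follows from the first, because $\chi$ commutes with the $\partial_i$ and its kernel is the nilradical.
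Theorem \ref{main:B} leaves out ten pairs $(\g,d)$, and we do not know whether it holds for them.

The proof has three steps.
First we lift the quadratic Casimir.
Its one-loop obstruction determines the critical level, and its two-loop obstruction vanishes by a symmetry of the theta graph.
Next we obtain the other generators as iterated commutators of modes of central elements with Chern classes.
The latter are central for trivial reasons, so no further obstruction has to be computed.
This step is modeled on the identity $P(\partial)=\frac1{m!}\ad(\frac12\Delta)^m(P)$ for the Laplacian $\Delta$ and a polynomial $P$ of degree $m$, which Heckman \cite{Hec91} used for Dunkl operators.
It also uses Givental's convolution of invariants \cite{Giv80,DPP15}.
The Pfaffian cannot be reached in this way for large rank, and in the last step we lift it by interpolation in the rank.

\subsection*{Organization}

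In \S\ref{s:center} we define the derived center and construct the spectral sequence which computes it.
In \S\ref{s:general} we compute its first differential and treat the non-critical levels.
\S\ref{s:critical} contains the construction of the Segal--Sugawara vectors other than the Pfaffian, which is the subject of \S\ref{s:pf}.

\subsection*{Notations and terminology}
\begin{itemize}
\item Throughout, $d\ge3$ is odd, $z=(z_1,\dots,z_d)$, $dz=dz_1\cdots dz_d$ and $d\bar z=d\bar z_1\cdots d\bar z_d$. The ideal of $0$ in $\C[z]$ is $\mathfrak m$, and $\mathbf e_i$ is the $i$-th unit multi-index.
\item $\g$ is a simple Lie algebra with a nondegenerate invariant form $(-,-)$, adjoint group $G$, Cartan subalgebra $\h$, positive roots $\Delta_+$ and Weyl group $W$.
\item A homogeneous polynomial $P$ is identified with the symmetric form satisfying $P(x,\dots,x)=P(x)$. Its gradient is $\nabla P$.
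\item $\cJ X$ is the scheme of maps from $\operatorname{Spec}\C[[z]]$ to $X$.
\item Commutators and symmetric powers are graded, and Koszul signs are often suppressed. We write $\doteq$ for equality up to a nonzero constant.
\end{itemize}

\section{The derived center}
\label{s:center}

In this section we realize the derived center as the cohomology of an algebra of differential operators.
We also construct a small model of the underlying complex.

\subsection{The higher Kac--Moody factorization algebras}

Let $\cG=\Omega^{0,*}(\C^d)\otimes\g$, and let $\cG_c$ be its compactly supported part.
Write $A$ for the tautological coordinate on $\cG[1]$, and $Q$ for the vector field given by $QA=-\bar\partial A-\frac12[A,A]$.
For $\theta\in(\Sym^{d+1}\g^\vee)^\g$, the local functional
\[
  \phi_\theta(A)=\frac{\varepsilon_d}{(2\pi i)^d(d+1)!}\int_{\C^d}\theta(A,\partial A,\dots,\partial A)
\]
satisfies $Q\phi_\theta=0$ \cite{FHK19,GW21}.
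Here $\varepsilon_d=\pm1$ is a sign convention depending only on $d$, which we fix in the proof of Proposition \ref{prop:oneloop}.

\begin{dfn}[\cite{GW21}]
The \emph{higher Kac--Moody factorization algebra} of level $\theta$ assigns to an open set $U$ the Chevalley--Eilenberg chains of $\Omega^{0,*}_c(U)\otimes\g$, twisted by $\phi_\theta$.
We call its value $\bbU_\theta=\bigoplus_q\Sym^q(\cG_c[1])$ on $\C^d$ the \emph{vacuum module}.
\end{dfn}

As in \cite{CG17}, tensor powers of $\cG$ and $\cG_c$ are completed, so they consist of smooth forms on powers of $\C^d$.

\subsection{Differential operators}

Let $\cD^{p,q}$ be the space of continuous maps $\Sym^p(\cG[1])\to\Sym^q(\cG_c[1])$ with compactly supported Schwartz kernel.
We regard such a map as a differential operator of \emph{order} $q$ on $\cG[1]$ whose coefficients have degree $p$ in $A$.
Composition makes
\[
  \cD=\bigoplus_{q\ge0}\prod_{p\ge0}\cD^{p,q}
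\]
an associative algebra; the product over $p$ is taken in each cohomological degree.
Explicitly $ab=\sum_{k\ge0}a\circ_kb$, where $a\circ_kb$ is the sum of all ways of inserting $k$ outputs of $a$ into inputs of $b$.
Put
\[
  D=[Q+\phi_\theta,-].
\]
To define this, multiply the densities of $Q$ and $\phi_\theta$ by a cutoff function equal to $1$ on a large ball, so that they lie in $\cD$.
The terms $\circ_0$ cancel in a commutator.
Hence each component of $Da$ is independent of the cutoff once the ball is large enough.
For the same reason $D$ is a derivation, and $Q^2=0=Q\phi_\theta$ gives $D^2=0$.
The quotient complex $\bigoplus_q\cD^{0,q}$ is $\bbU_\theta$.
The whole of $\cD$ is the complex of cochains of $\cG$ with coefficients in $\bbU_\theta$, for the $L_\infty$-action given by the adjoint action and by insertion into $\phi_\theta$.

Call $a\in\cD$ \emph{basic} if it is $G$-invariant and vanishes when one of its inputs is a constant in $\g\subset\cG$.
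Inserting a constant into the density of $\phi_\theta$ gives a total derivative.
Therefore the basic elements form a dg subalgebra.
Let $\cB$ be the sum of its weight spaces for the scalar action of $S^1$ on $\C^d$.

\begin{dfn}
\label{dfn:center}
The \emph{derived center} of level $\theta$ is $\cZ_\theta=H^*(\cB,D)$.
\end{dfn}

The translations $\tau_w$ for $w\in\C^d$ act on the basic subalgebra, and their holomorphic generators $\partial_i$ act on $\cZ_\theta$ by derivations.
The contraction $\eta_i=\partial/\partial(d\bar z_i)$ is a derivation of the bracket of $\cG$.
It annihilates $\phi_\theta$, since a form in its image has no top component.
So it acts on the basic subalgebra by a derivation, and
\begin{equation}
\label{eq:descent}
  \frac{\partial}{\partial\bar w_i}\tau_w=\pm\tau_w[D,\eta_i].
\end{equation}
For $a,b\in\cD$, each component of $[\tau_wa,b]$ is a smooth, compactly supported function of $w$.
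Integrals over $w$ are always taken componentwise.

\begin{lem}
The algebra $\cZ_\theta$ is graded commutative.
\end{lem}
\begin{proof}
For cocycles $a,b$, put $\Phi(t)=[\tau_{(t,0,\dots,0)}a,b]$.
By \eqref{eq:descent} and the Cauchy--Pompeiu formula,
\[
  [a,b]=-\frac1\pi\int_\C\frac{\partial\Phi}{\partial\bar t}\,\frac{d^2t}{t}
  =\pm\frac1\pi D\int_\C[\tau_{(t,0,\dots,0)}\eta_1a,b]\,\frac{d^2t}{t}.\qedhere
\]
\end{proof}

\subsection{The spectral sequence}

Introduce $\g$-valued variables
\[
  c(z)=\sum_{\nu\ne0}c_\nu z^\nu,\qquad B(z)=\sum_\nu B_\nu z^\nu,\qquad x_i=c_{\mathbf e_i}.
\]
The \emph{ghost} $c_\nu$ has degree $1$ and weight $|\nu|$.
The variable $B_\nu$ has the even degree $d-1$ and weight $d+|\nu|$.
Let $C$ be the algebra of $G$-invariant polynomials in these variables, with the differential
\[
  D_0c=-\tfrac12[c,c],\qquad D_0B=-[c,B].
\]
Thus $C=C^*(\g[z],\g;\C[\cJ\g])$.
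We call the degree in $B$ the order, and write $H^{p,q}$ for the cohomology of $C$ with $p$ ghosts and order $q$.

Filter $\cB$ by the subcomplexes $F_q\cB$ of operators of order at most $q$.
The \emph{symbol} $\sigma(a)\in C$ of $a\in\gr_q\cB$ is obtained by inserting $c(z)$ into every input and integrating every output against $B(z)dz$.

\begin{prop}
\label{prop:symbol}
The map $\sigma\colon\gr\cB\to C$ is a quasi-isomorphism of dg algebras.
\end{prop}
\begin{proof}
The product of $\gr\cB$ is $\circ_0$, and its differential is the Chevalley--Eilenberg differential for the adjoint action on $\Sym(\cG_c[1])$.
So $\sigma$ is a map of dg algebras.
The filtration by $p$ is complete, so it suffices to treat $(\cD^{p,q},\bar\partial)$.

Kernels are compactly supported Dolbeault currents on $X=\C^{d(p+q)}$.
Convolution with a truncated Bochner--Martinelli kernel is a homotopy from the identity to a smoothing operator.
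It preserves the smooth kernels.
It also preserves the kernels of continuous maps between spaces of smooth forms, because translations act smoothly on these spaces.
Hence we may replace the kernels by $\Omega^{0,*}_c(X)$.
By Serre duality the cohomology of this complex is $\mathcal O(X)'$, placed in top degree.
Its $S^1$-weight spaces are dual to the spaces of homogeneous polynomials.
Finally, the basic elements form a direct summand for $\bar\partial$, since evaluation at $0$ splits off the constants from $\Omega^{0,*}(\C^d)$.
The resulting isomorphism is $\sigma$.
\end{proof}

We obtain a multiplicative spectral sequence converging to $\cZ_\theta$, with $E_1=H^*(C)$ and
\[
  d_k\colon (p,q)\longmapsto(p+k(d-1)+1,\ q-k).
\]
The derivations $\partial_i$ act on it.

\begin{dfn}
A class in $H^{p,q}$ is \emph{liftable} if it is the symbol of a cocycle in $F_q\cB$.
\end{dfn}

Liftable classes are killed by all the $d_k$.
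They are closed under products and under the $\partial_i$.
Every class of order $0$ is liftable, since $F_0\cB=\gr_0\cB$.

By the main theorem of \cite{MS19}, the invariant polynomials on $\g\otimes\C[z]/(z_1^n,\dots,z_d^n)$ are freely generated by the Taylor coefficients of the $P_i(B(z))$.
Letting $n\to\infty$, we get
\[
  H^{0,*}=\C[\cJ\g]^{\g[z]}=\C[\partial^\nu P_i],\qquad P_i=P_i(B_0).
\]
Restriction from this algebra to $\cJ\h$ is injective, because $\h\to\h/W$ is generically \'etale.

Since $H^{p,q}$ lies in degree $p+q(d-1)$, we have $\cZ_\theta^j=H^j(F_q\cB)$ for $q=\lfloor j/(d-1)\rfloor$.
Define $\chi\colon\cZ_\theta\to H^{0,*}$ in degree $j$ as the symbol of order $j/(d-1)$ if this number is an integer, and as zero otherwise.
This is an algebra homomorphism, and its image is spanned by the liftable classes in $H^{0,*}$.

\begin{lem}
The kernel of $\chi$ is the nilradical of $\cZ_\theta$.
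\end{lem}
\begin{proof}
The target is a domain.
Conversely, let $a\in\ker\chi$ have degree $j$ and weight $n$.
It is represented in some $F_q\cB$ with $q(d-1)<j$.
Then $a^s$ comes from $H^{sj}(F_{sq}\cB)$, to which only groups $H^{p,*}$ with $p\ge s$ contribute.
The ghosts are odd, and there are finitely many of each weight.
So for large $s$ no monomial of weight $sn$ has $s$ or more ghosts, and $a^s=0$.
\end{proof}

\subsection{The minimal model}
\label{ss:minimal}

Let $I\subset\Omega_c^{0,*}(\C^d)$ be the algebra of $U(d)$-finite forms.
Its cohomology is the graded dual of $\C[z]$, placed in degree $d$.
Let $V\subset\bbU_\theta$ be the algebraic symmetric algebra on $I\otimes\g[1]$.
Restriction of the inputs and the inclusion of $V$ give filtered maps
\[
  \cB\longrightarrow C^*(\g[z],\g;\bbU_\theta)\longleftarrow C^*(\g[z],\g;V).
\]
Here we take sums of homogeneous cochains of bounded order.
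By the proof of Proposition \ref{prop:symbol}, the symbol identifies all three $E_1$-pages with $H^*(C)$.
This justifies the formula for $\cZ_\theta$ in the introduction.

The last complex is the $G$-invariant part of the chains of an $L_\infty$-algebra over $C^*(\mathfrak m\otimes\g)$.
This $L_\infty$-algebra is the central extension of $I\otimes\g$ defined by $\phi_\theta$, and its central generator is set equal to $1$.
Choose a $U(d)$-equivariant contraction of $I$ onto its cohomology, and apply homotopy transfer \cite[\S10.3]{LV12}.
We obtain a differential
\[
  D=D_0+D_1+D_2+\cdots
\]
on $C$, where $D_k$ is $U(d)$-equivariant and lowers the order by $k$.
We also obtain a filtered map $(C,D)\to C^*(\g[z],\g;V)$ inducing the identity on $E_1$.
Hence a class is liftable if and only if it is the leading term of a $D$-cocycle in $C$.

The transfer formula has the following form for $k\ge1$.
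\begin{itemize}
\item[(T)] $D_k$ is a differential operator given by a sum over rooted trees. The leaves are ghosts $c_\nu$ or derivatives $\partial/\partial B_\nu$, and the internal vertices are Lie brackets. Either the root is some $B_\nu$ and there are $k+1$ derivatives, or the root is $\theta$ and there are $k$ derivatives. The coefficients do not depend on $\g$ or $\theta$.
\end{itemize}
The identity $D^2=0$ uses only the axioms of a metric Lie algebra and the invariance of $\theta$.
It therefore holds in any $\C$-linear symmetric monoidal category.

\section{General level}
\label{s:general}

In this section we compute $d_1$ after restricting $c$ and $B$ to $\h$.
This restriction kills the image of $D_0$, so it is defined on $E_1$.

\subsection{The one-loop obstruction}

\begin{prop}
\label{prop:oneloop}
Let $F\in H^{0,*}$.
Up to a nonzero constant, $d_1F|_\h$ is the derivative of $F|_{\cJ\h}$ in the direction $v(z)$ defined by
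\[
  (v(z),y)=(\theta-\theta_c)(\partial_1c(z),\dots,\partial_dc(z),y)\qquad(y\in\h).
\]
\end{prop}
\begin{proof}
Both sides are derivations commuting with the $\partial_i$.
So we may take $F=P(B_0)$, provided that the constant does not depend on $P$.
By weight, $d_1F$ then involves only $B_0$ and the $x_i$.
We may therefore compute in $C^*(\mathfrak a,V)$, where $\mathfrak a=\bigoplus_iz_i\h$ and $c=\sum_iz_ix_i$.

Let $\alpha$ be a root or zero, and put $\xi_i=\alpha(x_i)$.
On $I\otimes\g_\alpha$, the part of the differential preserving the order is $\bar\partial+\sum_iz_i\xi_i$.
Choose $\varrho\in C_c^\infty(\mathbb R)$ with $\varrho(0)=1$, and define
\[
  \omega_\alpha=\kappa\prod_{i=1}^d\Bigl(\xi_i+d\bar z_i\frac{\partial}{\partial t}\Bigr)\varrho(t)\Big|_{t=|z|^2}.
\]
This is a version of the Mathai--Quillen Thom form.
It is closed, because the differential acts on it as $\sum_iz_i(\xi_i+d\bar z_i\partial_t)$.
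For every $f\in C_c^\infty(\mathbb R)$, polar coordinates give
\[
  \int f^{(d)}(|z|^2)\,d\bar z\,dz=\pm(2\pi i)^df(0).
\]
We choose $\kappa=\pm(2\pi i)^{-d}$ so that $\int\omega_\alpha dz=1$.
From the identity
\[
  (\xi_i+d\bar z_i\partial_s)(-\xi_i+d\bar z_i\partial_t)=\xi_id\bar z_i(\partial_s+\partial_t)
\]
we get $\omega_\alpha\omega_{-\alpha}=\pm\kappa^2\xi_1\cdots\xi_d\,(\varrho^2)^{(d)}(|z|^2)\,d\bar z$.
Hence
\begin{equation}
\label{eq:wheel}
  \int\omega_\alpha\omega_{-\alpha}\,dz=\pm(2\pi i)^{-d}\alpha(x_1)\cdots\alpha(x_d).
\end{equation}
The top components of these forms are radial, so they pair with $B(z)$ only through $B_0$.

Regard $P$ as an element of $\Sym\g$, and replace each $e\in\g_\alpha$ by $\omega_\alpha\otimes e$.
The result is a cocycle of the associated graded complex with symbol $P(B_0)$.
Two terms of $D$ lower its order by one.
The term coming from $\phi_\theta$ has the symbol
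\[
  \pm\varepsilon_d(2\pi i)^{-d}\,\theta(x_1,\dots,x_d,\nabla P(B_0)).
\]
The other term brackets two factors.
For $B_0\in\h$, only pairs of opposite root vectors contribute to it.
Normalize them by $(e_\alpha,e_{-\alpha})=1$, so that $([e_\alpha,e_{-\alpha}],B_0)=\alpha(B_0)$.
The equivariance of $\nabla P$ gives
\[
  \alpha(B_0)\frac{\partial^2P}{\partial e_\alpha\partial e_{-\alpha}}(B_0)=\alpha(\nabla P(B_0)).
\]
By \eqref{eq:wheel}, the symbol of the second term is
\[
  \pm(2\pi i)^{-d}\sum_{\alpha\in\Delta_+}\alpha(x_1)\cdots\alpha(x_d)\,\alpha(\nabla P(B_0)).
\]
Both signs depend only on $d$.
We fix $\varepsilon_d$ so that they agree, as they do for $d=1$ in the usual convention.
The sum is then $\pm(2\pi i)^{-d}(\theta-\theta_c)(x_1,\dots,x_d,\nabla P(B_0))$.
\end{proof}

\subsection{Triviality of the center}

\begin{thm}
\label{thm:general}
If $\theta\ne\theta_c$, then the image of $\chi$ is $\C$.
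\end{thm}
\begin{proof}
By Chevalley's theorem, $\lambda=(\theta-\theta_c)|_\h$ is nonzero.
Let $F\in H^{0,*}$ be liftable.
Evaluate the cochain $d_1F|_\h=0$ on $(f_1h,\dots,f_dh)$, where $f_j\in\mathfrak m$ and $h\in\h$.
By Proposition \ref{prop:oneloop}, the derivative of $F|_{\cJ\h}$ in the direction $\det(\partial_if_j)\nabla\lambda(h)$ vanishes.
Every polynomial is such a Jacobian.
The vectors $\nabla\lambda(h)$ span a nonzero $W$-submodule of $\h$, and hence span $\h$.
So $F|_{\cJ\h}$ is constant, and therefore $F$ is constant.
\end{proof}

\section{Critical level}
\label{s:critical}

From now on $\theta=\theta_c$.
In this section we lift the quadratic Casimir $S=\frac12(B_0,B_0)$, and use its modes to lift other invariants.

\subsection{The Sugawara vector}

Let $\cA$ be the space of Jacobi diagrams with legs labeled by the $c_\nu$ and $B_\nu$.
These are unitrivalent graphs with oriented vertices, modulo the AS and IHX relations.
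They are the invariant polynomials for the universal metric Lie algebra, and there is an evaluation map $\cA\to C$.
The form $\theta_c$ is the value of a wheel.
By \S\ref{ss:minimal}, the operators $D_k$ are defined on $\cA$, and $D^2=0$ there.
By (T), $D_k$ takes a connected diagram to a sum of connected diagrams with $k$ more loops.

Let $\cA_2\subset\cA$ be spanned by the connected two-loop diagrams all of whose legs are ghosts.
Define the \emph{excess} of an expression in the ghosts as its weight minus the number of ghosts.
It is nonnegative, and $D_0$ lowers it by one.
We write $H_e$ for homology in excess $e$.

\begin{lem}
\label{lem:twoloop}
The group $H_1(\cA_2,D_0)$ vanishes in even weights.
\end{lem}
\begin{proof}
Let $\cL$ be the free graded Lie algebra on the $c_\nu$, with the differential $D_0$.
Let $U$ be its enveloping algebra, with antipode $u\mapsto\bar u$.
Let $M=(U\otimes U)_\cL$ be the coinvariants of the adjoint action.
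We first describe $\cA_2$ by the standard method of beads (see \cite{GK04}, and \cite{KS25} for a similar two-loop calculation).

A diagram in $\cA_2$ consists of a core, which is a theta graph or a dumbbell, with trees attached to its edges.
An IHX relation is indexed by a graph with one four-valent vertex.
The number of half-edges of the core at this vertex is $0$, $2$, $3$ or $4$.
The relations of the first two kinds say that the trees along an oriented edge form an element of $U$, called a bead.
Reversing the edge applies the antipode.
The relations of the third kind push an element of $\cL$ through a vertex of the core.
Using them at one vertex, we remove the bead from one edge of the theta graph, or from the bridge of the dumbbell.
The other vertex then imposes $\cL$-coinvariance on the two remaining beads.

Modulo these three kinds of relations, the theta diagrams $\Theta(u,v)$ form the coinvariants $M_\Gamma$ under the automorphism group $\Gamma=S_3\times\mathbb Z/2$ of the theta graph.
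In particular
\[
  \Theta(u,v)=\Theta(v,u)=\Theta(\bar u,\bar v),
\]
where the second equality comes from exchanging the two vertices.
The dumbbells $\Xi(u,v)$ form the quotient of $M$ by $\Xi(u,v)=\Xi(v,u)=-\Xi(\bar u,v)$.
The relations of the fourth kind are
\[
  \Xi(u,v)=\Theta(u,v)-\Theta(\bar u,v).
\]
The right hand side already satisfies the relations imposed on $\Xi$.
So these relations only eliminate the dumbbells, and $\cA_2\simeq M_\Gamma$.

It now suffices to show that the element $\iota(u\otimes v)=\bar u\otimes\bar v$ of $\Gamma$ acts by $-1$ on $H_1(M)$ in even weight $n$.
The dg algebra $U$ is the dual of the bar construction of $\C[z]$.
Its homology is the exterior algebra $\Lambda=\Lambda[x_1,\dots,x_d]$, which lies in excess $0$.
Hence $H_1(M)$ embeds into $H_0(K)$, where $K=\ker(U\otimes U\to M)$.
The action map $\cL\otimes U\otimes U\to K$ is surjective, and it intertwines $1\otimes\iota$ with $\iota$.
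So $H_0(K)$ is a quotient of $H_0(\cL)\otimes\Lambda\otimes\Lambda$.
The space $H_0(\cL)$ is spanned by the $x_i$, since the $[x_i,x_j]$ are boundaries.
The antipode acts on $\Lambda^j$ by $(-1)^j$.
Thus $\iota$ acts in weight $n$ by $(-1)^{n-1}$.
\end{proof}

\begin{thm}
\label{thm:sugawara}
For every simple $\g$, the class $S$ is liftable.
\end{thm}
\begin{proof}
We work in $\cA$, where $S$ is a single edge and $D_0S=0$.
The element $D_1S$ is a sum of connected one-loop diagrams, and hence by IHX a sum of wheels.
By degree and weight, each wheel has one leg $B_0$ and $d$ legs among the $x_i$.
By $SU(d)$-invariance, $D_1S$ is a multiple of the diagram
\[
  \sum_{s\in S_d}\operatorname{sgn}(s)\tr(\ad B_0\ad x_{s(1)}\cdots\ad x_{s(d)}).
\]
As $d$ is odd, this diagram is nonzero on the Cartan subalgebra of $\mathfrak{sl}_2$.
But $D_1S$ vanishes there by Proposition \ref{prop:oneloop}.
So $D_1S=0$ in $\cA$.

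Now $D^2=0$ gives $D_0D_2S=0$.
The element $D_2S$ lies in $\cA_2$, and has weight $2d$ and $2d-1$ ghosts.
By Lemma \ref{lem:twoloop}, $D_2S=D_0Y$ for some $Y\in\cA_2$.
Since $Y$ has order $0$, we obtain $D(S-Y)=0$.
It remains to evaluate this identity on $\g$.
\end{proof}

\subsection{Modes of central elements}

Put $\eta=\eta_1\cdots\eta_d$.
For $a,b\in\cB$ and $1\le i\le d$, define
\[
  \{a,b\}_i=\int_{\C^d}w_i\,[\tau_w\eta a,b]\,d^{2d}w\in\cB.
\]
This is an instance of the secondary products obtained by descent in field theory \cite{BBB+20,OY20}.
For a homogeneous invariant $R$, let $\delta_{R,i}$ be the odd derivation of $C$ given by
\[
  \delta_{R,i}\,c(z)=z_i\nabla R(B(z)),\qquad\delta_{R,i}\,B(z)=0.
\]
In particular
\begin{equation}
\label{eq:delta}
  \delta_{R,i}\,x_i=\nabla R(B_0),\qquad\delta_{R,i}\,x_j=0\quad(j\ne i).
\end{equation}

\begin{prop}
\label{prop:modes}
If $R(B_0)$ is liftable, then $\delta_{R,i}$ takes liftable classes to liftable classes.
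\end{prop}
\begin{proof}
Let $a\in F_m\cB$ be a cocycle with symbol $R(B_0)$, and let $b\in F_q\cB$ be a cocycle.
By \eqref{eq:descent}, $D[\tau_w\eta a,b]$ is a sum of $\bar w_j$-derivatives of compactly supported functions.
Since $w_i$ is holomorphic, integration by parts shows that $\{a,b\}_i$ is a cocycle.
It has order at most $m+q-1$.
We claim that its symbol is a nonzero multiple of $\delta_{R,i}\sigma(b)$.

Only the terms $\circ_1$ contribute to the symbol.
Evaluate all uncontracted legs on holomorphic polynomials $c$ and $B$.
A holomorphic input is killed by $\eta_j$, and an output in the image of $\eta_j$ pairs to zero with $B\,dz$.
So all the $\eta_j$ must act on the contracted leg, where they extract the coefficient of $d\bar z$.

Consider $(\tau_w\eta a)\circ_1b$.
Let $g_w(u)$ be the coefficient of $d\bar u$ in the free output of $a$, when its other legs are evaluated on $c(\cdot+w)$ and $B(\cdot+w)$.
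It is a holomorphic polynomial in $w$.
Since $\sigma(a)=R(B_0)$, the moment $\int u^\nu g_w(u)\,d^{2d}u$ vanishes for $\nu\ne0$, and is a nonzero constant times $\nabla R(B(w))$ for $\nu=0$.
Hence the function inserted into $b$ is
\[
  \int w_i\,g_w(z-w)\,d^{2d}w=\int(z_i-u_i)\,g_{z-u}(u)\,d^{2d}u\doteq z_i\nabla R(B(z)).
\]
This term gives $\delta_{R,i}\sigma(b)$.

Next consider $b\circ_1(\tau_w\eta a)$.
Let $g$ be the coefficient of $d\bar z$ in the free output of $b$, and expand $c(\cdot+w)$ and $B(\cdot+w)$ in powers of $w$.
We get a finite sum of values of $a$ in which the contracted input has the form
\[
  \int w^\nu g(u+w)\,d^{2d}w=\int(y-u)^\nu g(y)\,d^{2d}y.
\]
This is a holomorphic polynomial in $u$.
So these are values of $\sigma(a)$ with at least one ghost input, and they vanish.
\end{proof}

\subsection{Higher Segal--Sugawara vectors}

For an invariant $P$ of degree $m$ and $0\le j\le\min(m,d)$, put
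\[
  P^{(j)}=P(x_1,\dots,x_j,B_0,\dots,B_0)\in C.
\]
This is a cocycle, because $D_0x_i=0=D_0B_0$.
For $j=m$ it is a component of the Chern class attached to $P$.

\begin{prop}
\label{prop:low}
If $m\le d+1$, then all the $P^{(j)}$ are liftable.
In particular $P(B_0)=P^{(0)}$ is liftable.
\end{prop}
\begin{proof}
By \eqref{eq:delta} we have $\delta_{S,j}P^{(j)}=\pm P^{(j-1)}$.
By Theorem \ref{thm:sugawara} and Proposition \ref{prop:modes}, it is enough to treat the largest $j$.
If $m\le d$, then $P^{(m)}$ has order $0$ and is liftable.

If $m=d+1$, then $P$ is a level.
The differential of level $\theta_c+tP$ is $D+t[\phi_P,-]$, so $[\phi_P,-]$ anticommutes with $D$.
Apply it to a cocycle in $F_2\cB$ with symbol $S$.
We get a cocycle of order at most $1$.
In its symbol, one output of the lift of $S$ is paired with $B$ and the other with $P(\partial_1c,\dots,\partial_dc,-)$.
So the symbol is a nonzero multiple of $P^{(d)}$.
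\end{proof}

This finishes the proof of Theorem \ref{main:A}.
To reach higher degrees we use the \emph{convolution} $P*R=(\nabla P,\nabla R)$, which has degree $\deg P+\deg R-2$.

\begin{lem}
\label{lem:conv}
If $\deg P\le d+1$ and $R(B_0)$ is liftable, then $(P*R)(B_0)$ is liftable.
\end{lem}
\begin{proof}
By \eqref{eq:delta}, $\delta_{R,1}P^{(1)}\doteq(P*R)(B_0)$.
Apply Propositions \ref{prop:modes} and \ref{prop:low}.
\end{proof}

For a classical Lie algebra we use the trace form of the vector representation, and write $p_j=\tr B_0^j$.

\begin{thm}
\label{thm:generators}
Let $d\ge d_0(\g)$.
If $\g$ is not of type $D$, then every invariant polynomial is liftable.
In type $D$, all the $p_{2j}$ are liftable.
\end{thm}
\begin{proof}
For $\mathfrak{sl}_N$ we have $p_3*p_j=3j(p_{j+1}-\frac1Np_2p_{j-1})$.
In types $B$, $C$, $D$ we have $p_4*p_{2j}=8j\,p_{2j+2}$.
Since $d+1\ge4$, Lemma \ref{lem:conv} shows by induction that all power sums are liftable.

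For exceptional $\g$ we use the following result (\cite{Giv80}, \cite[Theorem 1.5]{DPP15}).
If $P$ and $R$ are indecomposable homogeneous invariants, and there is an indecomposable invariant of degree $\deg P+\deg R-2$, then $P*R$ is indecomposable.
In the following table, the second column lists degrees of generators covered by Proposition \ref{prop:low}.
An arrow labeled $m$ is convolution with the generator of degree $m$.
\[
\begin{array}{c|l|l}
G_2&2,6&\\
F_4&2,6,8&8\xrightarrow{6}12\\
E_6&2,5,6&5\xrightarrow{5}8,\quad 6\xrightarrow{5}9\xrightarrow{5}12\\
E_7&2,6,8&6\xrightarrow{6}10\xrightarrow{6}14\xrightarrow{6}18,\quad 8\xrightarrow{6}12\\
E_8&2,8,12&8\xrightarrow{8}14\xrightarrow{8}20,\quad 12\xrightarrow{8}18\xrightarrow{8}24\xrightarrow{8}30
\end{array}
\]
In each case we obtain a liftable generator of every basic degree.
\end{proof}

\section{The Pfaffian}
\label{s:pf}

In this section $\g=\mathfrak{so}_N$ with $N=2n$ and $n\ge4$, realized by antisymmetric matrices.
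We write $J=B_0$.
We first show that every obstruction vanishes on $\h$.
Then we show that the obstructions for $\Pf(J)$, taken for all $n$ at once, lie in a complex whose cohomology is detected on $\h$.

\subsection{Restriction to the Cartan subalgebra}

\begin{lem}
\label{lem:cartan}
Let $y\in C$, and suppose that $Dy$ has order at most $q$.
Then the component of $Dy$ of order $q$ vanishes on $\h$.
\end{lem}
\begin{proof}
The classes $\tr(J^{2j-1}x_i)$ are liftable for all $j\ge1$ and all $i$.
Indeed, for $i=1$ they are multiples of $S^{(1)}$ or of $\delta_{p_{2j-2},2}\,p_4^{(2)}$, and the same argument applies to the other $i$.

Let $\mathsf d=\mathsf d(J)$ be the product of the determinant and the discriminant of $\g$.
It is a polynomial in the $p_{2j}$, so it is liftable and we may invert it in the spectral sequence.
Let $\g^\circ$ and $\h^\circ$ be the loci where $\mathsf d\ne0$, and let $H'\subset G$ be the normalizer of $\h$.
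Then $\g^\circ=G\times^{H'}\h^\circ$, and so $\cJ\g^\circ=\cJ G\times^{\cJ H'}\cJ\h^\circ$.
The relative Lie algebra cohomology $H^*(C)$ is the rational cohomology of $\cJ G$ with coefficients in $\C[\cJ\g]$.
By Shapiro's lemma, restriction to $\h$ gives
\[
  E_1[\mathsf d^{-1}]\simeq\bigl(\C[\cJ\h^\circ]\otimes\Lambda[c_\nu^a\mid\nu\ne0,\ 1\le a\le n]\bigr)^W,
\]
where $a$ indexes the standard coordinates of $\h$.

The restriction of $\partial^\mu\tr(J^{2j-1}x_i)$ is a nonzero multiple of $\sum_aJ_a^{2j-1}c^a_{\mu+\mathbf e_i}$, plus terms containing ghosts of smaller weight.
The matrix $(J_a^{2j-1})_{1\le a,j\le n}$ is invertible on $\h^\circ$.
Choose one expression $\nu=\mu+\mathbf e_i$ for each $\nu\ne0$.
The corresponding classes are $W$-invariant, and they freely generate the exterior algebra over $\C[\cJ\h^\circ]$.
Hence they generate $E_1[\mathsf d^{-1}]$ over $H^{0,*}[\mathsf d^{-1}]$.

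Now suppose that $d_1,\dots,d_{k-1}$ vanish after localization.
Then $d_k$ is a derivation of $E_1[\mathsf d^{-1}]$ which commutes with the $\partial_i$.
It kills the above classes and the $p_{2j}$.
It kills $\Pf$, since $\Pf$ is invertible and $\Pf^2$ is a polynomial in the $p_{2j}$.
So $d_k=0$, and the localized spectral sequence degenerates.

The component in the statement is a $D_0$-cocycle whose class dies in the spectral sequence.
This class is therefore annihilated by a power of $\mathsf d$.
After restriction to $\h$, the element $\mathsf d$ is not a zero divisor.
\end{proof}

\subsection{Words in the variables}

Let $T$ be the free graded associative algebra on the letters $c_\nu$ and $B_\nu$, with the differential $D_0$, and let $T_+$ be its augmentation ideal.
Let $u\mapsto\bar u$ be the anti-involution which changes the sign of each letter.
It corresponds to the transposition of matrices.
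Since $D_0J=0$, we have complexes
\[
  \mathsf C=\bigl(T_+/[T,T]\bigr)\big/(u-\bar u),\qquad
  \mathsf N=\bigl(T_+/(JT+TJ)\bigr)\big/(u+\bar u).
\]
The abelianization $T^{\mathrm{ab}}$ has zero differential.
The first assertion below is the familiar calculation behind the stable derived Harish-Chandra homomorphism \cite{BFP+17}.

\begin{lem}
\label{lem:words}
The maps $T_+/[T,T]\to T^{\mathrm{ab}}$ and $T_+/(JT+TJ)\to T^{\mathrm{ab}}/(J)$ are injective on cohomology.
The same holds for the induced maps on their direct summands $\mathsf C$ and $\mathsf N$.
\end{lem}
\begin{proof}
Let $\mathsf R=\C[z]\otimes\Lambda[\epsilon]$ with $\epsilon$ odd.
Then $T$ is the graded dual of the bar construction of $\mathsf R$, so $H^*(T)=\Lambda[x_1,\dots,x_d]\otimes\C[J]$.
The first map is dual to the antisymmetrization map from $\Lambda^{j+1}\mathsf R_+$ to Connes' cyclic complex of $\mathsf R_+$.
The reduced cyclic homology of the free graded commutative algebra $\mathsf R$ is $\Omega^j_{\mathsf R}/d\Omega^{j-1}_{\mathsf R}$, modulo constants if $j=0$ \cite[\S3.2, \S5.4]{Lod98}.
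The cycle $a_0\wedge\dots\wedge a_j$ corresponds to a nonzero multiple of $a_0\,da_1\cdots da_j$.
So the dual map is surjective on homology.

For the second map, put $T'=T_+/JT$.
Its cohomology has the basis $x_L=x_{l_1}\cdots x_{l_s}$, indexed by the nonempty subsets $L=\{l_1<\dots<l_s\}$ of $\{1,\dots,d\}$.
Right multiplication by $J$ is injective on $T'$, with cokernel $T_+/(JT+TJ)$.
Since $D_0B_{\mathbf e_l}=-[x_l,J]$, the element
\[
  y_L=\sum_{t=1}^s(-1)^t\,x_{l_1}\cdots x_{l_{t-1}}B_{\mathbf e_{l_t}}x_{l_{t+1}}\cdots x_{l_s}
\]
satisfies $D_0y_L=[x_L,J]$.
So right multiplication by $J$ is zero on $H^*(T')$, and the cohomology of its cokernel has the basis $\{x_L,y_L\}$.
These elements are linearly independent in $T^{\mathrm{ab}}/(J)$.
\end{proof}

We also need traces involving $J^{-1}$.

\begin{lem}
\label{lem:indep}
Take a basis of the space of nonempty reduced cyclic words in $J^{\pm1}$ and the other letters, modulo $u=\bar u$.
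Their traces on $\mathfrak{so}_N$ satisfy no polynomial relation over $\C[N]$ which holds for all large $n$.
The same is true for commutative words and their traces on $\h$.
\end{lem}
\begin{proof}
On $\mathfrak{gl}_n\subset\mathfrak{so}_{2n}$, the function $\tr u$ becomes $\tr(u+\bar u)$.
Put $J=1+Y$ and expand in $Y$.
This preserves the linear independence of cyclic words modulo constants.
A relation involves finitely many words.
After subtracting constants and changing the basis, we may assume that their lowest order terms are linearly independent.
The traces of cyclic words in generic $n\times n$ matrices satisfy no relation of degree at most $n$ \cite{Pro76}.
The same holds for commutative words in diagonal matrices, and in both cases odd letters reduce to even ones by polarization.
So for each large $n$ all coefficients of the relation vanish.
\end{proof}

\subsection{Interpolation in the rank}

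Let $\psi$ be a column of $N$ odd variables, and put
\[
  \langle F\rangle=\int e^{\psi^tJ\psi/2}F\,d\psi,\qquad\text{so that}\quad\langle1\rangle=\Pf(J).
\]
Let $\cM$ be the $\C[N]$-span of the sequences, indexed by $n\ge4$,
\begin{equation}
\label{eq:monomial}
  \Bigl\langle\,\prod_{i=1}^s\tr(u_i)\prod_{j=1}^t\psi^tw_j\psi\Bigr\rangle\in C(\mathfrak{so}_{2n})\qquad(u_i,w_j\in T_+).
\end{equation}
We say that \eqref{eq:monomial} has \emph{height} $s+2t$, and filter $\cM$ by height.
The module $\cM$ is graded by the number of ghosts, by the order minus $n$, and by the weight minus $nd$.

Every $D_k$ preserves $\cM$.
Indeed, the bracket, the inverse form and $\theta_c$ of $\mathfrak{so}_N$ are combinations of products of Kronecker symbols with coefficients in $\C[N]$.
Differentiating the exponential in $J$ produces a factor $\psi_a\psi_b$.
So by (T), $D_k$ sends \eqref{eq:monomial} to a sum of complete contractions of letters and $\psi$'s.
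The sum is finite by weight, and the contractions are again of the form \eqref{eq:monomial}, up to powers of $N$.

\begin{prop}
\label{prop:detect}
A $D_0$-cocycle in $\cM$ which vanishes on $\h$ for all $n$ is a $D_0$-coboundary in $\cM$.
\end{prop}
\begin{proof}
We first show that
\begin{equation}
\label{eq:grM}
  \gr\cM\simeq\C[N]\otimes\Sym(\mathsf C\oplus\mathsf N)
\end{equation}
as complexes.
Let $F$ be an integrand as in \eqref{eq:monomial}, and let $u\in T$.
The Berezin integral of $\sum_a\partial_{\psi_a}\bigl((u\psi)_ae^{\psi^tJ\psi/2}F\bigr)$ vanishes.
This expresses $\langle\psi^tJu\psi\cdot F\rangle$ through $\langle\tr(u)F\rangle$ and terms of the same height as $F$.
By transposition, the same holds for words ending in $J$.
Hence \eqref{eq:monomial} defines a surjective chain map from the right hand side of \eqref{eq:grM} to $\gr\cM$.

Suppose that $J$ is invertible.
By Wick's theorem, \eqref{eq:monomial} equals $\Pf(J)$ times
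\[
  \pm\prod_i\tr(u_i)\prod_j\tr(J^{-1}w_j)+\cdots,
\]
where in each omitted term several of the $J^{-1}w_j$ are merged into one trace.
Give a reduced cyclic word height $2$ if it contains $J^{-1}$, and height $1$ otherwise.
Then the omitted terms have smaller height.
The space $\mathsf N$ is spanned by the words $w$ which neither begin nor end with $J$, and such a word is determined by the cyclic word $J^{-1}w$.
So $w\mapsto J^{-1}w$ embeds $\mathsf N$ into the span of the cyclic words of height $2$, taken modulo $u=\bar u$.
Lemma \ref{lem:indep} now gives \eqref{eq:grM}.

Apply the same expansion on $\h$, with commutative words.
The word $J^{-1}w$ has height $2$ exactly when $w$ does not contain $J$.
So the term of top height is computed by the two maps of Lemma \ref{lem:words}.
Let $o\in\cM$ be a cocycle vanishing on $\h$.
By Lemma \ref{lem:indep}, its leading term in \eqref{eq:grM} is killed by the map induced by these two maps.
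By Lemma \ref{lem:words} and the K\"unneth formula, the leading term is a coboundary.
We subtract a coboundary from $o$ and conclude by induction on the height.
\end{proof}

\begin{thm}
\label{thm:pfaffian}
For all $n\ge4$ and all odd $d\ge3$, the class $\Pf(J)$ is liftable.
\end{thm}
\begin{proof}
Put $a_0=\langle1\rangle$.
Suppose that we have found $a_j\in\cM$ of order $n-j$ for $j<k$, such that $D(a_0+\dots+a_{k-1})$ has order at most $n-k$ for all $n$.
Its component of order $n-k$ is
\[
  o_k=\sum_{j=1}^kD_ja_{k-j}\in\cM.
\]
This is a $D_0$-cocycle, and it vanishes on $\h$ by Lemma \ref{lem:cartan}.
By Proposition \ref{prop:detect}, $o_k=-D_0a_k$ for some $a_k\in\cM$ of order $n-k$.
So the induction continues.
For each fixed $n$, the sum $a_0+\dots+a_n$ is a $D$-cocycle with leading term $\Pf(J)$.
\end{proof}

Together with Theorem \ref{thm:generators}, this proves Theorem \ref{main:B}.

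\section{Future directions}

We end with three problems which this note leaves open.
\begin{enumerate}[label=(\roman*)]
\item Theorem \ref{main:B} is not proved for $G_2$ and $E_6$ with $d=3$, for $F_4$ and $E_7$ with $d=3,5$, and for $E_8$ with $d=3,5,7,9$. In these cases some of the Chern classes used in \S\ref{s:critical} are not available, and there is no interpolation in the rank.
\item For $d=1$, the spectrum of the center is the space of opers for the Langlands dual Lie algebra. We have not determined the nilradical of $\cZ_\theta$, or the action of coordinate changes on the derived center. The latter is needed in order to quantize the Hitchin Hamiltonians on the derived moduli of $G$-bundles over a variety of odd dimension, by the localization suggested by \cite{BD,FHK19}.
\item For even $d$ the variables $B_\nu$ are odd, and the quadratic Casimir vanishes identically. The derived center in this case requires a different approach.
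\end{enumerate}

\begin{thebibliography}{BBB+20}

\bibitem[BBB+20]{BBB+20}
C.~Beem, D.~Ben-Zvi, M.~Bullimore, T.~Dimofte and A.~Neitzke,
\emph{Secondary products in supersymmetric field theory},
Ann.\ Henri Poincar\'e \textbf{21} (2020), 1235--1310.

\bibitem[BD]{BD}
A.~Beilinson and V.~Drinfeld,
\emph{Quantization of Hitchin's integrable system and Hecke eigensheaves}, preprint.

\bibitem[BFP+17]{BFP+17}
Yu.~Berest, G.~Felder, S.~Patotski, A.~C.~Ramadoss and T.~Willwacher,
\emph{Representation homology, Lie algebra cohomology and the derived Harish-Chandra homomorphism},
J.\ Eur.\ Math.\ Soc.\ \textbf{19} (2017), 2811--2893.

\bibitem[Cha26]{Cha26}
C.-M.~Chang,
\emph{Super-Chevalley restriction and relative Lie algebra cohomology over the $2|3$ algebra},
preprint (2026); arXiv:2604.23549.

\bibitem[CG17]{CG17}
K.~Costello and O.~Gwilliam,
\emph{Factorization Algebras in Quantum Field Theory, Volume 1},
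Cambridge Univ.\ Press, 2017.

\bibitem[DPP15]{DPP15}
C.~De Concini, P.~Papi and C.~Procesi,
\emph{The adjoint representation inside the exterior algebra of a simple Lie algebra},
Adv.\ Math.\ \textbf{280} (2015), 21--46; arXiv:1311.4338.

\bibitem[FHK19]{FHK19}
G.~Faonte, B.~Hennion and M.~Kapranov,
\emph{Higher Kac--Moody algebras and moduli spaces of $G$-bundles},
Adv.\ Math.\ \textbf{346} (2019), 389--466.

\bibitem[FF92]{FF92}
B.~Feigin and E.~Frenkel,
\emph{Affine Kac--Moody algebras at the critical level and Gelfand--Dikii algebras},
Int.\ J.\ Mod.\ Phys.\ A \textbf{7}, Suppl.\ 1A (1992), 197--215.

\bibitem[FGT08]{FGT08}
S.~Fishel, I.~Grojnowski and C.~Teleman,
\emph{The strong Macdonald conjecture and Hodge theory on the loop Grassmannian},
Ann.\ of Math.\ \textbf{168} (2008), 175--220.

\bibitem[Fre07]{Fre07}
E.~Frenkel,
\emph{Langlands Correspondence for Loop Groups},
Cambridge Univ.\ Press, 2007.

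\bibitem[FT06]{FT06}
E.~Frenkel and C.~Teleman,
\emph{Self-extensions of Verma modules and differential forms on opers},
Compos.\ Math.\ \textbf{142} (2006), 477--500.

\bibitem[GK04]{GK04}
S.~Garoufalidis and A.~Kricker,
\emph{A rational noncommutative invariant of boundary links},
Geom.\ Topol.\ \textbf{8} (2004), 115--204.

\bibitem[Giv80]{Giv80}
A.~B.~Givental,
\emph{Convolution of invariants of groups generated by reflections and associated with simple singularities of functions},
Funct.\ Anal.\ Appl.\ \textbf{14} (1980), 81--89.

\bibitem[GWW25]{GWW25}
Z.~Gui, M.~Wang and B.~R.~Williams,
\emph{Higher-dimensional chiral algebras in the Jouanolou model and free-field realization},
preprint (2025); arXiv:2510.26608.

\bibitem[GW21]{GW21}
O.~Gwilliam and B.~R.~Williams,
\emph{Higher Kac--Moody algebras and symmetries of holomorphic field theories},
Adv.\ Theor.\ Math.\ Phys.\ \textbf{25} (2021), 129--239.

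\bibitem[Hec91]{Hec91}
G.~J.~Heckman,
\emph{A remark on the Dunkl differential-difference operators},
in \emph{Harmonic Analysis on Reductive Groups}, Progr.\ Math.\ \textbf{101}, Birkh\"auser, 1991, 181--191.

\bibitem[KS25]{KS25}
Y.~Kuno and M.~Sato,
\emph{On the 2-loop part of the Johnson cokernel},
preprint (2025); arXiv:2508.19041.

\bibitem[Lod98]{Lod98}
J.-L.~Loday,
\emph{Cyclic Homology}, 2nd ed., Springer, 1998.

\bibitem[LV12]{LV12}
J.-L.~Loday and B.~Vallette,
\emph{Algebraic Operads}, Springer, 2012.

\bibitem[MS19]{MS19}
T.~Macedo and A.~Savage,
\emph{Invariant polynomials on truncated multicurrent algebras},
J.\ Pure Appl.\ Algebra \textbf{223} (2019), 349--368; arXiv:1607.06411.

\bibitem[Mol13]{Mol13}
A.~I.~Molev,
\emph{Feigin--Frenkel center in types $B$, $C$ and $D$},
Invent.\ Math.\ \textbf{191} (2013), 1--34.

\bibitem[OY20]{OY20}
J.~Oh and J.~Yagi,
\emph{Poisson vertex algebras in supersymmetric field theories},
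Lett.\ Math.\ Phys.\ \textbf{110} (2020), 2245--2275.

\bibitem[Pro76]{Pro76}
C.~Procesi,
\emph{The invariant theory of $n\times n$ matrices},
Adv.\ Math.\ \textbf{19} (1976), 306--381.

\bibitem[Ras12]{Ras12}
S.~Raskin,
\emph{A geometric proof of the Feigin--Frenkel theorem},
Represent.\ Theory \textbf{16} (2012), 489--512.

\bibitem[Yan26]{Yan26}
T.~Yano,
\emph{Wakimoto-type realization via BV quantization},
preprint (2026); arXiv:2611.37355.

\end{thebibliography}
\end{document}
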